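\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\jfn}{\mathsf{j}}
\newcommand{\filt}{\mathscr{F}}
\newcommand{\out}{\mathscr{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ri}{\mathcal{R}}

\title[Sharp transitions of the stochastic heat flow]{Sharp transitions of the stochastic heat flow on exponentially large scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

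\begin{abstract}
We show that the critical two-dimensional Stochastic Heat Flow (SHF) with parameter $\theta$, observed at time $t$ on the spatial scale $\sqrt t\,\exp(cte^\theta)$, has two sharp transitions as $te^\theta\to\infty$. The mass of a ball passes from $0$ to $\infty$ at $c=\tilde c$, and spatial averages pass from $0$ to $1$ at $c=\hat c\geq4\tilde c$. This proves two conjectures of Berger, Caravenna, and Turchi. Within the second transition, the averages follow a deterministic Gaussian profile, with value $1/2$ at $c=\hat c$. Along the Gaussian Multiplicative Chaos (GMC) coupling of Clark and Tsai, this profile is decorated by a Poisson process of spikes.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the critical two-dimensional Stochastic Heat Flow (SHF) at large time or strong disorder. The SHF was constructed in \cite{CSZ23} as the limit of directed polymers in the critical window, and was characterized axiomatically in \cite{Tsai}. It is a family of random measures $Z^\theta_{s,t}(\d x,\d y)$ on $\R^2\times\R^2$, where $s\le t$ are times and $\theta\in\R$ is the disorder strength. We study the marginal
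\[
Z^\theta_t(\d x):=Z^\theta_{0,t}(\d x,\R^2).
\]
Its mean is the Lebesgue measure. Even so, it converges locally to $0$ as $t\to\infty$ \cite{CSZ25} and as $\theta\to\infty$ \cite{CT}. The mean is carried by peaks that become ever higher and rarer.

It is natural to ask how far one has to look to find these peaks. Fix a probability density $\varphi$ on $\R^2$, write $\varphi_R:=R^{-2}\varphi(\cdot/R)$, and for $\rho\geq0$ consider the \textbf{average} and the \textbf{mass}
\begin{equation}\label{e.AB}
A^\theta_t(\rho):=Z^\theta_t\big(\varphi_{\sqrt t\,e^\rho}\big),
\qquad
B^\theta_t(\rho):=t^{-1}Z^\theta_t\big(\{|x|\le\sqrt t\,e^\rho\}\big).
\end{equation}
By scaling, their laws depend on $(t,\theta)$ only through
\[
\tau:=te^\theta .
\]
Berger, Caravenna, and Turchi \cite[Theorems 1.5 and 1.7]{BCT} showed that the relevant scale is $\rho\asymp\tau$. As $\tau\to\infty$, both $A^\theta_t(c\tau)$ and $B^\theta_t(c\tau)$ tend to $0$ for small $c$, while $A^\theta_t(c\tau)\to1$ and $B^\theta_t(c\tau)\to\infty$ for large $c$. They conjectured that each transition takes place at a single point, $\tilde c$ for the mass and $\hat c$ for the average \cite[Conjectures 1.6 and 1.8]{BCT}. They left open whether $\tilde c=\hat c$, and they asked whether the average has a nondeterministic limit at $c=\hat c$ \cite[Remark 1.9]{BCT}.

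We prove both conjectures and answer both questions. Let $\Phi$ be the standard normal distribution function.

\begin{thm}\label{t.average}
There exist $\hat c,\hat\sigma\in(0,\infty)$ such that, for every probability density $\varphi$ and every $\e>0$,
\[
\lim_{\tau\to\infty}\ \sup_{\rho\geq0}\
\P\Big[\Big|A^\theta_t(\rho)-\Phi\Big(\frac{\rho-\hat c\,\tau}{\hat\sigma\sqrt\tau}\Big)\Big|>\e\Big]=0 .
\]
In particular, $A^\theta_t(c\tau)$ converges in probability to $0$ when $c<\hat c$, to $\frac12$ when $c=\hat c$, and to $1$ when $c>\hat c$.
\end{thm}

For the mass we find the exact growth rate at every $c>0$. Put $\square:=[0,1)^2$ and $X_t:=Z^0_t(\square)$.

\begin{thm}\label{t.mass}
The limit $\Lambda(p):=\lim_{t\to\infty}t^{-1}\log\E X_t^p$ exists for $p\in(0,1]$. For every $c>0$,
\[
\frac1\tau\log B^\theta_t(c\tau)\longrightarrow
\Psi(c):=\inf_{0<p<1}\frac{\Lambda(p)+2c}{p}
\quad\text{in probability as }\tau\to\infty .
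\]
The function $\Psi$ is continuous and strictly increasing, and it vanishes at $\tilde c:=-\frac12\inf\Lambda$. Further, $\hat c=\frac12\Lambda'(1^-)$, the equality $\Psi(c)=2c$ holds exactly when $c\geq\hat c$, and
\begin{equation}\label{e.constants}
0<4\tilde c\le\hat c\le\tfrac14,\qquad \hat\sigma^2\geq\hat c .
\end{equation}
\end{thm}

\noindent
Thus the mass vanishes exponentially fast for $c<\tilde c$ and diverges exponentially fast for $c>\tilde c$. We do not compute $\tilde c,\hat c,\hat\sigma$ explicitly. The bounds \eqref{e.constants} refer to the normalization of \cite{Tsai,CT}. The conventions of \cite{BCT} differ by time reversal, a linear rescaling, and a shift of $\theta$, which only multiply the constants by fixed positive factors.

The closest earlier results determine exponents up to multiplicative constants. Besides \cite{BCT}, see \cite{BTZ,LX} for fractional moments of the SHF, and \cite{BN} for the free energy and moment exponents of lattice polymers. The form of our answers is that of sums of independent random exponentials \cite{BBM}, where the value $1/2$ also appears; see \cite{CrM} for the lattice parabolic Anderson model. In \cite{BBM} the tail of the summands is an assumption. For the SHF, obtaining the corresponding information is the main task.

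\subsection{The critical window along the GMC coupling}
Clark and Tsai \cite{CT} discovered that increasing $\theta$ by $a$ amounts to taking a Gaussian Multiplicative Chaos (GMC) of strength $a$ over the polymer measure. Driving this GMC by Brownian motions couples all values of $\theta$ and makes $\theta\mapsto A^\theta_t(\rho)$ a continuous martingale. We recall this \textbf{GMC coupling} in Section~\ref{s.gmc}.

Fix $t$ and $\varphi$, and view the transition as taking place in $\theta$. Under the GMC coupling, put
\[
N_\rho(v):=A_t^{\theta_\rho(v)}(\rho),\qquad
\theta_\rho(v):=\log\frac{\rho}{\hat c\,t}+\frac{\hat\sigma\,v}{\sqrt{\hat c\,\rho}},\qquad
m(v):=\Phi(-v).
\]
Theorem~\ref{t.average} gives $N_\rho(v)\to m(v)$ in probability as $\rho\to\infty$, for each $v$. This convergence is not uniform, and a random limit emerges at the level of the process.

\begin{thm}\label{t.spikes}
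Take $v_0<\cdots<v_k$. As $\rho\to\infty$, the minimum of $N_\rho$ over $[v_{j-1},v_j]$ converges in probability to $m(v_j)$. The maxima over these $k$ intervals converge jointly in law to independent variables $\Xi_1,\ldots,\Xi_k$ with
\[
\P[\Xi_j>y]=\frac{m(v_{j-1})-m(v_j)}{y-m(v_j)},\qquad y\geq m(v_{j-1}).
\]
\end{thm}

\noindent
To picture the limit, take a Poisson process of points $(v,y)\in\R\times(0,\infty)$ with intensity $\Phi'(v)\,\d v\,y^{-2}\d y$. For each point, attach to the graph of $m$ the vertical segment from $m(v)$ to $m(v)+y$. The $\Xi_j$ have the law of the maxima of the resulting set over the $k$ intervals.

\subsection{Singular measures, challenges, ideas}
The average is a sum of exponentially many, nearly independent copies of $X_t$. Such a sum is governed by the truncated means $\E[X_t\wedge L]$, and hence by the \textbf{size-biased} law of $\log X_t$. Let $S_t$ be a variable with this law:
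\begin{equation}\label{e.S}
\E f(S_t)=\E[X_t\,f(\log X_t)],\qquad H(t):=\E S_t=\E[X_t\log X_t].
\end{equation}
Size-biasing is a classical tool for polymers \cite{Bir}, and it also underlies \cite{BCT}. Theorem~\ref{t.average} requires a central limit theorem for $S_t$, with positive mean and positive variance per unit time.

The first challenge is that $Z^\theta_t$ is singular \cite{CSZ25}. There are no point-to-point partition functions, so the usual ways of concatenating time intervals are unavailable. We join two long intervals through one of unit length, and bound the cost by the logarithmic energies of the measures on its two sides. Logarithmic energy was used to control initial data in \cite{BN}. Our observation is that an \emph{exponentially large} bound on a Riesz energy gives a \emph{polynomial} bound on the logarithmic energy. As a result, $S_t$ is additive in $t$ up to errors of order $\log t$. A central limit theorem follows, in the spirit of \cite{CD}, without any mixing estimate.

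The second challenge is that additivity says nothing about whether the limiting mean and variance vanish. Here we use the key idea of \cite{CT}: although the SHF has no driving white noise, an increment of $\theta$ is a genuine Gaussian noise, and the SHF is nearly deterministic as $\theta\to-\infty$. Shifting this noise shows that $\Var S_t\geq2H(t)$ and separates $\tilde c$ from $\hat c$. The extinction result that \cite{CT} derived from the same structure gives $H(t)\gg\log t$, which additivity upgrades to linear growth. In particular, we do not use the estimates of \cite{BCT}.

\subsection*{Outline}
Section~\ref{s.tools} collects the background. Section~\ref{s.gluing} proves two gluing estimates, and Section~\ref{s.entropy} uses the GMC structure to prove nondegeneracy. Section~\ref{s.truncated} determines the truncated means. We prove Theorems~\ref{t.average}--\ref{t.mass} in Section~\ref{s.proofs} and Theorem~\ref{t.spikes} in Section~\ref{s.spikes}. Two technical lemmas are proved in the appendices.

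\section{Background and tools}\label{s.tools}

We write $C$ for finite positive constants that may change from line to line, and $|\eta|$ for the total mass of a measure $\eta$. When $\theta$ is omitted, it equals $0$.

\subsection{The SHF and its polymer measure}\label{s.shf}
Let $\hk(t,x):=e^{-|x|^2/2t}/2\pi t$, and let $\filt_I$ be the sigma algebra generated by $Z_{s,t}$ for $[s,t]\subset I$. We use the following facts from \cite{Tsai}. The mean of $Z^\theta_{s,t}$ is $\hk(t-s,x-y)\,\d x\,\d y$. Intervals with disjoint interiors give independent sigma algebras. The law of the SHF is invariant under translations of space and time, and
\begin{equation}\label{e.scaling}
Z^\theta_{rt}(\sqrt r\,\d x)\ \text{ has the law of }\ r\,Z^{\theta+\log r}_t(\d x),\qquad r>0 .
\end{equation}
By independence and the Chapman--Kolmogorov equation, $X_t$ is a mean-one martingale in $t$. Hence $\E[X_t\wedge L]$ is nonincreasing in $t$.

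The polymer measure $M^\theta_{[s,t]}$ of \cite{CM} is a random measure on paths $\gamma\in C([s,t],\R^2)$. The marginal of $(\gamma(s),\gamma(t))$ is $Z^\theta_{s,t}$, and the mean is the Wiener measure with Lebesgue-distributed starting point. We need the \textbf{gap property} \cite[Proposition 2.1]{CT}. Let $I_1,\ldots,I_k\subset[s,t]$ be disjoint closed intervals, all endpoints being dyadic. The conditional expectation of $M_{[s,t]}$ given $\bigvee_j\filt_{I_j}$ is obtained by keeping $M_{I_j}$ on each $I_j$ and using Brownian transitions on the rest of $[s,t]$. When the gaps between the intervals are closed, with one end of each gap fixed, these sigma algebras increase to $\filt_{[s,t]}$.

\subsection{Conditional GMC}\label{s.gmc}
The following statement combines Theorem 1.1, Proposition 1.2, and Section 2.3 of \cite{CT}.

\begin{thm}[Clark--Tsai]\label{t.CT}
Fix $t>0$ and $\theta_0\in\R$, and put $M:=M^{\theta_0}_{[0,t]}$. Let $\xi_1,\xi_2,\ldots$ be independent Brownian motions, independent of $M$. There are $M$-measurably random functions $v_i\in L^2(e^{-|\gamma(0)|}M(\d\gamma))$ such that, for each $a\geq0$, the measures
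\begin{equation}\label{e.kahane}
M^{(k)}_a:=M\,\exp\sum_{i=1}^k\Big(\xi_i(a)\,v_i-\frac a2\,v_i^2\Big)
\end{equation}
converge as $k\to\infty$ to a random measure $M_a$. It satisfies $\E[M_a\,|\,M,\xi_1,\ldots,\xi_k]=M_a^{(k)}$, and it has the law of $M^{\theta_0+a}_{[0,t]}$. Moreover, the measures $M^\theta_{[0,t]}$, $\theta\in\R$, can be coupled so that $(M_{[0,t]}^{\theta_0+a})_{a\geq0}$ has the law of $(M_a)_{a\geq0}$ for every $\theta_0$.
\end{thm}

For $f$ integrable under the Wiener measure, $a\mapsto M_af$ is a martingale in the filtration generated by $M$ and the Brownian motions. It therefore has a continuous modification, which we always use. We also need two consequences of Theorem~\ref{t.CT}, namely \cite[Corollaries 1.3 and 1.4]{CT}. First, $Z^\theta_t(\square)>0$ a.s. Second, $Z^\theta_{0,1}\to0$ vaguely as $\theta\to\infty$. Since the mean does not depend on $\theta$, the latter implies
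\begin{equation}\label{e.extinction}
Z^\theta_1(\varphi)\to0\ \text{ in probability as }\theta\to\infty,\qquad\varphi\in L^1(\R^2).
\end{equation}

\subsection{Second moments and energies}
Write $\bar x:=(x_1+x_2)/2$. In center-of-mass coordinates, the second moment formula \cite{GQT,Tsai} says that $\E\,Z^\theta_{0,t}(\d x_1,\d y_1)Z^\theta_{0,t}(\d x_2,\d y_2)$ has the density
\begin{equation}\label{e.second}
\hk(\tfrac t2,\bar x-\bar y)\,q^\theta(t,x_1-x_2,y_1-y_2),
\end{equation}
where
\begin{equation}\label{e.q}
q^\theta(t,x,y):=\hk(2t,x-y)+4\pi\int_{0<a<b<t}\d a\,\d b\ \hk(2a,x)\,\jfn^\theta(b-a)\,\hk(2(t-b),y)
\end{equation}
and $\jfn^\theta(r):=\int_0^\infty r^{u-1}e^{\theta u}\,\d u/\Gamma(u)$. The function $\jfn^\theta$ is continuous on $(0,\infty)$, and its Laplace transform at $\lambda>e^\theta$ equals $1/(\log\lambda-\theta)$. In particular,
\begin{equation}\label{e.weak}
\Var Z^\theta_t(\square)\le4\pi t\int_0^t\jfn^\theta(r)\,\d r\longrightarrow0\quad\text{as }\theta\to-\infty .
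\end{equation}

Put $\ell(x):=1+\log_+(1/|x|)$. For a finite nonzero measure $\eta$ on $\R^2$, define the \textbf{normalized logarithmic energy} and the \textbf{Riesz energy}
\[
\En(\eta):=\frac1{|\eta|^2}\int\ell(x_1-x_2)\,\eta(\d x_1)\eta(\d x_2),\qquad
\Ri(\eta):=\int\Big(1+\frac1{|x_1-x_2|}\Big)\eta(\d x_1)\eta(\d x_2).
\]
Jensen's inequality gives
\begin{equation}\label{e.jensen}
\En(\eta)\le1+\log\big(\Ri(\eta)/|\eta|^2\big).
\end{equation}

\begin{lem}\label{l.energy}
We have $q(1,x,y)\le C\,\ell(x)\ell(y)$. Further, let $\eta$ be either $Z_{0,t}(\square,\cdot)$ or the restriction of $Z_t$ to $\square$. For $\lambda>1$ and $t\geq1$,
\begin{equation}\label{e.riesz}
\E X_t^2\le\E\,\Ri(\eta)\le C(\lambda)\,e^{\lambda t}.
\end{equation}
\end{lem}

\begin{proof}
In \eqref{e.q} with $t=1$, one of $a$, $b-a$, $1-b$ is at least $1/3$. Bound the corresponding factor by a constant. Integrate the other two, using $\int_0^1\jfn<\infty$ and $\int_0^1\hk(2a,x)\,\d a\le C\ell(x)$. This gives the first bound.

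In both cases $|\eta|=X_t$, so $X_t^2\le\Ri(\eta)$. Compute $\E\,\Ri(\eta)$ from \eqref{e.second} and integrate out $\bar y$. The first term of \eqref{e.q} contributes at most $C$. The second contributes a convolution $4\pi(f_1*\jfn*f_2)(t)$ in time, where one of $f_1,f_2$ is at most $1$ and the other is at most $1+Cr^{-1/2}$. Multiply by $e^{-\lambda t}$, bound the former by its supremum, and bound the other two factors by their Laplace transforms.
\end{proof}

\subsection{Two auxiliary lemmas}
The proofs of the next two lemmas are in Appendices~\ref{a.clt} and \ref{a.cov}. For $z\in\Z^2$, put $X_{t,z}:=Z_t(z+\square)$.

\begin{lem}\label{l.clt}
Let $Y_2,Y_3,\ldots$ be square-integrable random variables. Suppose that for all $n,n'\geq2$ there is a coupling of $Y_{n+n'}$ with independent copies $Y'$ of $Y_n$ and $Y''$ of $Y_{n'}$ such that $\|Y_{n+n'}-Y'-Y''\|_2\le C\log(n+n')$. Then there exist $h\in\R$ and $\sigma\geq0$ such that
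\[
\E Y_n=hn+O(\log n),\qquad \frac{\Var Y_n}n\to\sigma^2,\qquad \frac{Y_n-hn}{\sqrt n}\Rightarrow\mathcal N(0,\sigma^2).
\]
\end{lem}

\begin{lem}\label{l.cov}
For $t\geq1$, $L>0$, and $z\in\Z^2$, we have $|\Cov(X_{t,0}\wedge L,X_{t,z}\wedge L)|\le CL\,e^{-|z|^2/Ct}$.
\end{lem}

\section{Gluing}\label{s.gluing}

In this section we compare $X_{t+1+s}$ with the product of independent copies of $X_t$ and $X_s$. We do so first under size-biasing and then on exponentially rare events. Throughout, $s,t\geq1$ are integers and $T:=t+1+s$. Define
\[
\phi(t,a):=\E\big[(e^{-a}X_t)\wedge1\big],\qquad a\in\R .
\]

\begin{prop}\label{p.additive}
There is a coupling of $S_T$ with independent copies $S'$ of $S_t$ and $S''$ of $S_s$ such that $\|S_T-S'-S''\|_2\le C\log T$.
\end{prop}

\begin{prop}\label{p.super}
For every $K<\infty$ there is $T_0$ such that, whenever $T\geq T_0$ and $|a|,|a'|\le KT$,
\[
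\phi(T,a+a')\geq C^{-1}T^{-10}\,\phi(t,a)\,\phi(s,a').
\]
\end{prop}

\subsection{The middle interval}
Put $\out:=\filt_{[0,t]}\vee\filt_{[t+1,T]}$, and consider the independent, $\out$-measurable measures
\[
\mu(\d x):=Z_{0,t}(\square,\d x),\qquad\nu(\d y):=Z_{t+1,T}(\d y,\R^2).
\]
For $w\in\R^2$, let $\nu_w$ be the restriction of $\nu$ to $w+\square$. Put $X':=|\mu|=X_t$ and $X''_w:=|\nu_w|$, and note that $X''_w$ has the law of $X_s$. The measure
\[
\Pi(\d x,\d y):=M_{[0,T]}\big(\gamma(0)\in\square,\ \gamma(t)\in\d x,\ \gamma(t+1)\in\d y\big)
\]
has total mass $X_T$.

\begin{lem}\label{l.middle}
For Borel sets $U,V\subset\R^2$,
\begin{align}
\E[\Pi(U\times V)\,|\,\out]&=\int_{U\times V}\hk(1,x-y)\,\mu(\d x)\nu(\d y),\label{e.cond1}\\
\E[\Pi(U\times V)^2\,|\,\out]&\le C\int_{U^2\times V^2}\hk(\tfrac12,\bar x-\bar y)\,\ell(x_1-x_2)\,\ell(y_1-y_2)\,\d\mu^{\otimes2}\,\d\nu^{\otimes2}.\label{e.cond2}
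\end{align}
\end{lem}

\begin{proof}
The identity \eqref{e.cond1} is the gap property. For dyadic $r\in(0,1/2)$, the same property shows that the conditional expectation of $\Pi$ given $\out\vee\filt_{[t+r,t+1-r]}$ is
\[
\Pi_r(\d x,\d y):=\mu(\d x)\,\nu(\d y)\int\hk(r,x-x')\,Z_{t+r,t+1-r}(\d x',\d y')\,\hk(r,y'-y).
\]
The integral is independent of $\out$. Its two-point function is \eqref{e.second} at time $1$, with the integral in \eqref{e.q} restricted to $r<a<b<1-r$. By Lemma~\ref{l.energy}, the bound \eqref{e.cond2} holds for $\Pi_r$. As $r\downarrow0$, martingale convergence gives $\Pi_r(U\times V)\to\Pi(U\times V)$ a.s. Fatou's lemma completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p.additive}}
Put $D_w:=\Pi(\R^2\times(w+\square))$. Since $\int D_w\,\d w=X_T$, the formula
\[
\Q(\d\omega,\d w):=D_w(\omega)\,\P(\d\omega)\,\d w
\]
defines a probability measure under which $\log X_T$ has the law of $S_T$.

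We first identify the laws of the two outer intervals under $\Q$. Let $\tilde\nu_w$ be $\nu_w$ translated back to $\square$. Take nonnegative functionals $F$ and $G$. By \eqref{e.cond1}, the independence of $\mu$ and $\nu$, and the translation invariance of $\nu$,
\begin{align}
\E_\Q\big[F(\mu)G(\tilde\nu_w)\big]
&=\E\Big[F(\mu)G(\nu_0)\int\d w\int\hk(1,x-y-w)\,\mu(\d x)\nu_0(\d y)\Big]\notag\\
&=\E[F(\mu)X']\ \E[G(\nu_0)X''_0].\label{e.factor}
\end{align}
Hence $\log X'$ and $\log X''_w$ are independent under $\Q$, with the laws of $S_t$ and $S_s$.

It remains to compare $X_T$ with $X'X''_w$. Fix the probability density $k(w):=(2\pi)^{-1}(1+|w|^2)^{-3/2}$. We claim that, for $u\geq0$, each of the following events has $\Q$-probability at most $Ce^{-u}$:
\begin{enumerate}
\item $D_w\le e^{-u}k(w)X'X''_w$;
\item $D_w\le e^{-u}k(w)X_T$;
\item $D_w\geq e^uK_w$, where $K_w:=X'X''_w\,\En(\mu)\En(\nu_w)$;
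\item $\En(\mu)\vee\En(\nu_w)\geq1+2T+2u$;
\item $|w|\geq e^u\sqrt T$.
\end{enumerate}

If $D'$ is any probability density with respect to $\P\otimes\d w$, then
\[
\Q[D_w\le e^{-u}D'_w]=\int\E\big[D_w;\,D_w\le e^{-u}D'_w\big]\,\d w\le e^{-u}.
\]
This gives (1) and (2). For (3), note that $K_w$ is $\out$-measurable. Apply \eqref{e.cond2} and translate by $w$ as in \eqref{e.factor}. The heat kernel then integrates to $1$ in $w$, so
\[
\E_\Q\Big[\frac{D_w}{K_w}\Big]=\int\E\Big[\frac{D_w^2}{K_w}\Big]\d w
\le C\,\E\Big[\frac{(X')^2\En(\mu)\,(X''_0)^2\En(\nu_0)}{K_0}\Big]=C\,\E[X'X''_0]=C .
\]
Markov's inequality gives (3). For (4), the relations \eqref{e.factor} and \eqref{e.riesz} give $\E_\Q[1/X']=1$ and $\E_\Q[\Ri(\mu)/X']\le Ce^{2T}$. Thus $\Ri(\mu)/(X')^2<e^{2T+2u}$ outside an event of probability $Ce^{-u}$, and \eqref{e.jensen} applies. The same argument works for $\nu_w$. For (5), the law of $w$ under $\Q$ is that of a Brownian motion at time $t+1$ plus a bounded variable, so $\E_\Q|w|\le C\sqrt T$.

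Recall that $D_w\le X_T$. Outside the five events, we therefore have
\[
e^{-u}k(w)\le\frac{X_T}{X'X''_w}\le\frac{e^{2u}(1+2T+2u)^2}{k(w)},
\qquad k(w)\geq C^{-1}e^{-3u}T^{-3/2}.
\]
So $|\log X_T-\log X'-\log X''_w|\le C(\log T+u)$ with $\Q$-probability at least $1-Ce^{-u}$. Integrating this tail bound proves the proposition. \qed

\subsection{Proof of Proposition~\ref{p.super}}
The Paley--Zygmund inequality and \eqref{e.riesz} give $\P[X_t\geq\frac12]\geq C^{-1}e^{-2t}$. Hence
\begin{equation}\label{e.apriori}
\phi(t,a)\geq C^{-1}e^{-2t-|a|}.
\end{equation}
Consider the event
\[
G':=\big\{X'\geq e^{-T^2},\ \ \Ri(\mu)\le e^{T^2},\ \ \mu(\{|x|>T^3\})\le\tfrac12e^{-T^2}\big\}.
\]
We have $\E\mu(\{|x|>T^3\})\le e^{-T^5/8}$. Together with \eqref{e.riesz} and Markov's inequality, this bounds the contribution of the complement of $G'$ to $\phi(t,a)$ by
\[
e^{KT-T^2}+Ce^{2T-T^2}+2e^{T^2-T^5/8}.
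\]
By \eqref{e.apriori}, this is at most $\frac12\phi(t,a)$ once $T\geq T_0$.

On $G'$, choose $z\in\Z^2$, as a function of $\mu$, such that the restriction $\mu_z$ of $\mu$ to $z+\square$ has mass at least $C^{-1}T^{-6}X'$. Given $\mu$, the translate of $\nu_z$ has the law of $\nu_0$. Put $G'':=\{X''_z\geq e^{-T^2},\ \Ri(\nu_z)\le e^{T^2}\}$. As before, the complement of $G''$ contributes at most half of $\phi(s,a')$.

On $G'\cap G''$, the inequality \eqref{e.jensen} gives $\En(\mu_z)\vee\En(\nu_z)\le CT^2$. Lemma~\ref{l.middle}, applied to $D:=\Pi((z+\square)^2)$, then yields
\[
\E[D\,|\,\out]\geq C^{-1}|\mu_z|X''_z,\qquad \E[D^2\,|\,\out]\le CT^4\big(|\mu_z|X''_z\big)^2 .
\]
By the Paley--Zygmund inequality, $X_T\geq D\geq C^{-1}T^{-6}X'X''_z$ with conditional probability at least $C^{-1}T^{-4}$. Since $(bxy)\wedge1\geq b\,(x\wedge1)(y\wedge1)$ for $b\in[0,1]$, we obtain
\[
\phi(T,a+a')\geq C^{-1}T^{-10}\,\E\Big[\big((e^{-a}X')\wedge1\big)1_{G'}\,\big((e^{-a'}X''_z)\wedge1\big)1_{G''}\Big].
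\]
The last expectation is at least $\frac14\phi(t,a)\phi(s,a')$. \qed

\section{Nondegeneracy from the conditional GMC}\label{s.entropy}

We have $\E e^{-S_t}=1$ and $\E e^{S_t}=\E X_t^2<\infty$, so $S_t$ is square integrable. By Proposition~\ref{p.additive}, Lemma~\ref{l.clt} applies to $Y_n:=S_{n-1}$. Thus there exist $h$ and $\sigma$ such that, along integers,
\begin{equation}\label{e.clt}
H(t)=ht+O(\log t),\qquad\frac{\Var S_t}t\to\sigma^2,\qquad\frac{S_t-ht}{\sqrt t}\Rightarrow\mathcal N(0,\sigma^2).
\end{equation}
This section establishes the following.

\begin{prop}\label{p.nondeg}
For $t>0$ and $p\in(0,2]$,
\begin{equation}\label{e.tangent}
\log\E X_t^p\geq p(p-1)H(t).
\end{equation}
Moreover, $0<h\le\frac12$ and $\sigma^2\geq2h$.
\end{prop}

The inequality \eqref{e.tangent} also follows from the moment comparison of Liu and Xie \cite{LX}. They apply the Gaussian convexity inequalities of Auffinger--Chen, Guerra, and Chen to lattice approximations. We derive it from Theorem~\ref{t.CT}, by shifting the noise of the GMC.

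\subsection{Shifting the noise}
The next lemma is the form of Gaussian convexity that we need. Its proof uses the F\"ollmer drift; see \cite{Leh}.

\begin{lem}\label{l.shift}
Let $\pi$ be a probability measure on $\R^k$ with a finite second moment, and let $\xi$ be a standard Gaussian vector. Put $F(y):=\log\int e^{y\cdot v-|v|^2/2}\pi(\d v)$ and $\kappa:=\E[F(\xi)e^{F(\xi)}]$. Then $\log\E e^{pF(\xi)}\geq p(p-1)\kappa$ for all $p>0$.
\end{lem}

\begin{proof}
Let $v$ have the law $\pi$, and let $Y_r$, $r\in[0,1]$, be $rv$ plus an independent Brownian motion. Then $Y_1$ has the density $e^F$ with respect to $\xi$. In the filtration of $Y$, the process $u_r:=\E[v\,|\,Y_{r'},\,r'\le r]$ is a square-integrable martingale with $u_1=\nabla F(Y_1)$, and $\beta_r:=Y_r-\int_0^ru$ is a Brownian motion. It\^o's formula gives $F(Y_1)=\int_0^1u\cdot\d\beta+\frac12\int_0^1|u|^2$. With $U:=\int_0^1u$, it follows that
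\[
\kappa=\E F(Y_1)=\tfrac12\,\E\int_0^1|u|^2,\qquad \E[u_1\cdot U]=\E\int_0^1|u|^2=2\kappa .
\]
The relative entropy of $\beta_1+pU$ with respect to $\xi$ is at most $\frac{p^2}2\E\int_0^1|u|^2=p^2\kappa$; see \cite[Proposition 1]{Leh}. Since $F$ is convex,
\[
F(\beta_1+pU)=F\big(Y_1+(p-1)U\big)\geq F(Y_1)+(p-1)\,u_1\cdot U .
\]
The Gibbs variational principle now gives
\[
\log\E e^{pF(\xi)}\geq p\big(\kappa+2(p-1)\kappa\big)-p^2\kappa=p(p-1)\kappa.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \eqref{e.tangent}]
Apply Theorem~\ref{t.CT} with $\theta_0<0$ and $a=-\theta_0$, and test against $f(\gamma):=1_\square(\gamma(0))$. Put $W_k:=M^{(k)}_af$ and $H_k:=\E[W_k\log W_k]$ for $k\geq0$. Then $W_0=Z^{\theta_0}_t(\square)>0$, and $W_k$ converges in $L^2$ to a variable with the law of $X_t$.

Condition on $M$. By \eqref{e.kahane}, the ratio $W_k/W_0$ has the form $e^{F(\xi)}$ of Lemma~\ref{l.shift}, with $\pi$ the law of $\sqrt a\,(v_1,\ldots,v_k)$ under $fM/W_0$. Write $\kappa(M)$ for the corresponding constant, and note that $\E[W_0\,\kappa(M)]=H_k-H_0$. The lemma, followed by Jensen's inequality under the probability measure $W_0\,\d\P$, gives
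\begin{align*}
\E W_k^p&\geq\E\Big[W_0\exp\big((p-1)\log W_0+p(p-1)\kappa(M)\big)\Big]\\
&\geq\exp\big((p-1)H_0+p(p-1)(H_k-H_0)\big).
\end{align*}
Send $k\to\infty$ and then $\theta_0\to-\infty$. Since $0\le H_0\le\Var W_0\to0$ by \eqref{e.weak}, we obtain \eqref{e.tangent}.
\end{proof}

\subsection{Proof of the bounds on $h$ and $\sigma$}
Near $p=1$,
\[
\log\E X_t^p=\log\E e^{(p-1)S_t}=(p-1)H(t)+\tfrac12(p-1)^2\,\Var S_t+O(|p-1|^3).
\]
Comparison with \eqref{e.tangent} shows that $\Var S_t\geq2H(t)$, so $\sigma^2\geq2h$. Taking $p=2$ in \eqref{e.tangent} and using \eqref{e.riesz} gives $2h\le\lambda$ for every $\lambda>1$.

To show that $h>0$, take $t=2^n$, and put $V_k:=\E[X_t\,|\,\filt_{[2^k,2^{k+1}]}]$ for $0\le k<n$. These variables are independent with mean one. Hence $\prod_kV_k$ is a probability density, and $\E[X_t\log(X_t/\prod_kV_k)]\geq0$. That is,
\begin{equation}\label{e.dyadic}
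H(2^n)\geq\sum_{k=0}^{n-1}\E[V_k\log V_k].
\end{equation}
By the gap property, $V_k$ is $Z_{2^k,2^{k+1}}(\d x,\R^2)$ tested against $\hk(2^k,\cdot)*1_\square$. In particular it does not depend on $n$. By \eqref{e.scaling}, it has the law of $Z_1^{k\log2}(\varphi^{(k)})$, where the densities $\varphi^{(k)}$ converge to $\hk(1,\cdot)$ in $L^1$. So \eqref{e.extinction} shows that $V_k\to0$ in probability. As $\E V_k=1$, no subsequence is uniformly integrable, and therefore $\E[V_k\log V_k]\to\infty$.

Now \eqref{e.dyadic} gives $H(2^n)/n\to\infty$. By \eqref{e.clt}, this is impossible when $h\le0$. The proof of Proposition~\ref{p.nondeg} is complete. \qed

\section{Truncated means}\label{s.truncated}

Here we turn the preceding estimates into asymptotics for the truncated means.

\begin{prop}\label{p.truncated}
The following hold as $t\to\infty$ along the reals.
\begin{enumerate}
\item\label{p.t1} Uniformly in $L>0$, we have $\E[X_t\wedge L]-\Phi\big((\log L-ht)/\sigma\sqrt t\big)\to0$.
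\item\label{p.t2} The limits $J(a):=-\lim t^{-1}\log\phi(t,at)$, $a\in\R$, and $\Lambda(p)$, $p\in(0,1]$, exist. The function $J$ is convex and nondecreasing, $J(a)\geq a\vee0$, and
\begin{equation}\label{e.duality}
J(a)=\sup_{0<p<1}\big(pa-\Lambda(p)\big).
\end{equation}
\item\label{p.t3} We have $\Lambda(p)\geq-p(1-p)h$ and $\Lambda'(1^-)=h$.
\end{enumerate}
\end{prop}

\begin{proof}
Truncated means and fractional moments of $X_t$ are monotone in $t$, and $\log\phi(t,a)$ is nonincreasing and $1$-Lipschitz in $a$. It is therefore enough to consider integer times.

\eqref{p.t1} Let $E$ be a standard exponential variable independent of $S_t$. Then
\[
\E[X_t\wedge L]=\E\big[1\wedge Le^{-S_t}\big]=\P[S_t-E\le\log L].
\]
The claim follows from \eqref{e.clt} and $\sigma>0$, because convergence in law to a continuous distribution is uniform.

\eqref{p.t2} Put $b_n(a):=-\log\phi(n-1,an)\geq0$ for $n\geq2$. Proposition~\ref{p.super} gives
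\[
b_{n+n'}(a)\le b_n(a)+b_{n'}(a)+C(a)\log(n+n').
\]
Hammersley's subadditive lemma \cite{Ham} allows any nondecreasing error $g(n+n')$ with $\sum g(n)/n^2<\infty$. Hence $b_n(a)/n$ converges to a finite limit $J(a)$, which is nondecreasing and $1$-Lipschitz. Proposition~\ref{p.super} with $s=t$ shows that $J$ is midpoint convex, and hence convex. The bound $\phi(t,a)\le1\wedge e^{-a}$ gives $J(a)\geq a\vee0$.

For $p\in(0,1)$, direct integration shows that
\[
\E X_t^p=p(1-p)\,t\int_\R\phi(t,at)\,e^{pat}\,\d a .
\]
The convergence to $J$ is locally uniform, and the integrand is at most $e^{pat}\wedge e^{-(1-p)at}$. Laplace's method gives $\Lambda(p)=\sup_a(pa-J(a))$. The Legendre transform of $J$ is infinite outside $[0,1]$, so convex duality yields \eqref{e.duality}. Also, $\Lambda(1)=0$.

\eqref{p.t3} The lower bound on $\Lambda$ follows from \eqref{e.tangent}. Since $\Lambda$ is convex on $(0,1]$, the derivative $\Lambda'(1^-)$ exists, and it is at most $h$.

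For the reverse inequality we use a fractional-moment decomposition, as in \cite{Lac}. Take the notation of Section~\ref{s.gluing} and $p\in[\frac12,1)$. By \eqref{e.cond1},
\[
X_T=\sum_{z\in\Z^2}D_z,\qquad\E[D_z\,|\,\out]\le g_zX''_z,\qquad g_z:=\int\sup_{y\in z+\square}\hk(1,x-y)\,\mu(\d x).
\]
The subadditivity and concavity of $x^p$ give $\E X_{t+1+s}^p\le\big(\sum_z\E g_z^p\big)\E X_s^p$. Iterating in $s$, we get
\[
(t+1)\Lambda(p)\le\log\sum_z\E g_z^p .
\]
We have $\sum_zg_z\le CX_t$ and $\E g_z\le Ce^{-|z|^2/Ct}$. Use H\"older's inequality for $|z|\le t^2$ and Jensen's inequality for $|z|>t^2$ to obtain
\[
\sum_z\E g_z^p\le Ct^{4(1-p)}\,\E X_t^p+Ce^{-t}.
\]
Now fix $K>0$ and take $p=1-K/t$. Then $\E X_t^p=\E e^{-KS_t/t}\to e^{-Kh}$. Indeed, $S_t/t\to h$ in probability, and $\E e^{-2KS_t/t}\le(\E e^{-S_t})^{2K/t}=1$ for $t\geq2K$. Sending $t\to\infty$ gives $-K\Lambda'(1^-)\le\log C-Kh$, with $C$ independent of $K$. Divide by $K$ and send $K\to\infty$.
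\end{proof}

\section{Spatial sums, proof of Theorems~\ref{t.average}--\ref{t.mass}}\label{s.proofs}

By \eqref{e.scaling}, we may take $\theta=0$, so that $\tau=t$. Set
\[
\hat c:=h/2,\qquad\hat\sigma:=\sigma/2 .
\]
Both proofs use the truncation method for sums of random exponentials \cite{BBM}, with Lemma~\ref{l.cov} replacing independence.

\subsection{Proof of Theorem~\ref{t.average}}
Put $R:=\sqrt t\,e^\rho\geq\sqrt t$. All estimates below are uniform in $\rho\geq0$. Since $\E|Z_t(f)|\le\|f\|_1$, we may assume that $\varphi$ is continuous with compact support. For the same reason, we may replace $Z_t(\varphi_R)$ by
\[
\Sigma:=\sum_{z\in\Z^2}w_zX_{t,z},\qquad w_z:=\int_{z+\square}\varphi_R .
\]
The weights sum to $1$, they are at most $CR^{-2}$, and at most $CR^2$ of them are nonzero.

Put $L_-:=R^2/t^2$, $L_+:=R^2t$, and $\Sigma_\pm:=\sum_zw_z(X_{t,z}\wedge L_\pm)$. Markov's inequality and Lemma~\ref{l.cov} give
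\[
\P[\Sigma\neq\Sigma_+]\le\frac{CR^2}{L_+}=\frac Ct,\qquad
\Var\Sigma_-\le\frac{C\,tL_-}{R^2}=\frac Ct .
\]
Since $\log L_\pm=2\rho+O(\log t)$, Proposition~\ref{p.truncated}\eqref{p.t1} shows that
\[
\E\Sigma_\pm=\Phi\Big(\frac{\rho-\hat c\,t}{\hat\sigma\sqrt t}\Big)+o(1).
\]
As $\Sigma_+\geq\Sigma_-$, it follows that $\Sigma_+-\Sigma_-\to0$ in $L^1$. These estimates together prove the theorem. \qed

\subsection{Proof of Theorem~\ref{t.mass}}
We begin with the constants. Proposition~\ref{p.truncated}\eqref{p.t3} and \eqref{e.duality} give $J(-h)=0$. The function $J$ is convex, nondecreasing, and unbounded, so it is strictly increasing wherever it is positive. By \eqref{e.duality}, we have $J(a)\le2c$ exactly when $a\le\Psi(c)$. Thus $\Psi(c)$ is the unique solution of $J(a)=2c$, and $\Psi$ is continuous and strictly increasing.

Next, $\Lambda'(1^-)=h>0$ gives $\inf\Lambda<0$, while $\Lambda(p)\geq-p(1-p)h$ gives $\inf\Lambda\geq-h/4$. Hence $0<\tilde c\le\hat c/4$. Also $J(0)=2\tilde c$, so $\Psi(\tilde c)=0$. The remaining bounds in \eqref{e.constants} are those of Proposition~\ref{p.nondeg}. Sending $p\to1$ in the definition of $\Psi$ shows that $\Psi(c)\le2c$. Equality holds exactly when $\Lambda(p)\geq-2c(1-p)$ for all $p$, which by convexity means $2c\geq\Lambda'(1^-)$.

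We turn to the convergence. The ball of radius $\sqrt t\,e^{ct}$ lies between two unions of unit lattice squares, each made of $n=e^{2ct+O(\log t)}$ squares. For either union, let $\Sigma$ be the sum of the corresponding $X_{t,z}$. Fix $a\in\R$, put $L:=e^{at}$, and let $\Sigma_L$ be the sum of the $X_{t,z}\wedge L$. Then
\[
\E\Sigma_L=L\,n\,\phi(t,at),\qquad n\,\phi(t,at)=e^{(2c-J(a))t+o(t)}.
\]
If $a>\Psi(c)$, then $J(a)>2c$, and
\[
\P[\Sigma\geq L]=\P[\Sigma_L\geq L]\le n\,\phi(t,at)\longrightarrow0 .
\]
If $a<\Psi(c)$, then $n\,\phi(t,at)$ grows exponentially. Each covariance in $\Var\Sigma_L$ is at most $\E(X_t\wedge L)^2\le L^2\phi(t,at)$. Use this bound at distances up to $t^2$ and Lemma~\ref{l.cov} at larger distances. By \eqref{e.apriori}, the latter contribution is negligible, so $\Var\Sigma_L\le Ct^4nL^2\phi(t,at)$ for large $t$. Chebyshev's inequality gives
\[
\P[\Sigma\le L]\le\P\big[\Sigma_L\le\tfrac12\E\Sigma_L\big]\le\frac{Ct^4}{n\,\phi(t,at)}\longrightarrow0 .
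\]
Hence $t^{-1}\log\Sigma\to\Psi(c)$ in probability. The factor $t^{-1}$ in \eqref{e.AB} does not affect the limit. \qed

\section{Spikes, proof of Theorem~\ref{t.spikes}}\label{s.spikes}

The proof combines Theorem~\ref{t.average} with a time change. The same device is used in \cite{BCCNP} to describe the spikes of diffusions with large noise.

Put $m_j:=m(v_j)$. By Section~\ref{s.gmc}, the process $N_\rho$ is a continuous nonnegative martingale on $[v_0,v_k]$. For $\tau=te^{\theta_\rho(v)}$ we have $(\rho-\hat c\tau)/(\hat\sigma\sqrt\tau)\to-v$ as $\rho\to\infty$. So Theorem~\ref{t.average} gives $N_\rho(v_j)\to m_j$ in probability.

We first treat the minima. Take $\e\in(0,m_j)$, and let $G$ be the event that $N_\rho\le m_j-\e$ somewhere in $[v_0,v_j]$. Optional stopping at the first such point and Markov's inequality give
\[
\P\big[G,\ N_\rho(v_j)\geq m_j-\tfrac\e2\big]\le\frac{m_j-\e}{m_j-\e/2}\,\P[G].
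\]
Hence $\P[G]\le(2m_j/\e)\,\P[N_\rho(v_j)<m_j-\frac\e2]\to0$. This proves that
\begin{equation}\label{e.min}
\min_{[v_0,v_j]}N_\rho\longrightarrow m_j\quad\text{in probability},
\end{equation}
and the same holds for the minimum over $[v_{j-1},v_j]$.

For the maxima, use the Dambis--Dubins--Schwarz theorem to write
\[
N_\rho(v)=N_\rho(v_0)-m_0+\beta(\alpha(v)).
\]
Here $\alpha$ is the quadratic variation of $N_\rho$ from $v_0$, and $\beta$ is a Brownian motion started at $m_0$, on a possibly enlarged probability space. Let $\zeta(y)$ be the first time that $\beta$ hits $y$. Take $j\geq1$ and a small $\e>0$. By \eqref{e.min} and the convergence of $N_\rho(v_0)$ and $N_\rho(v_j)$, with probability tending to one,
\[
\zeta(m_j+\e)\le\alpha(v_j)\le\zeta(m_j-\e).
\]
The law of $\beta$ does not depend on $\rho$, and $\zeta$ is a.s.\ continuous at $m_j$. Therefore $\alpha(v_j)-\zeta(m_j)\to0$ in probability.

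By the continuity of $\beta$, the maxima of $N_\rho$ converge jointly in law to the maxima of $\beta$ over the intervals $[\zeta(m_{j-1}),\zeta(m_j)]$. These are independent by the strong Markov property. The $j$th one exceeds $y$ when a Brownian motion started at $m_{j-1}$ hits $y$ before $m_j$. This has probability $(m_{j-1}-m_j)/(y-m_j)$. \qed

\appendix

\section{Nearly additive sequences}\label{a.clt}

\begin{proof}[Proof of Lemma~\ref{l.clt}]
Let $\lambda_n$ be the law of $Y_n-\E Y_n$, and let $\mathsf W$ be the quadratic Wasserstein distance. The assumption gives $\mathsf W(\lambda_{n+n'},\lambda_n*\lambda_{n'})\le C\log(n+n')$. For centered laws, independent couplings give
\[
\mathsf W(\lambda*\lambda',\tilde\lambda*\tilde\lambda')^2\le\mathsf W(\lambda,\tilde\lambda)^2+\mathsf W(\lambda',\tilde\lambda')^2 .
\]
Fix $K\geq2$, and put $d_j:=j^{-1/2}\,\mathsf W(\lambda_{jK},\lambda_K^{*j})$. Then $d_1=0$, and for $j\geq2$,
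\begin{equation}\label{e.halving}
d_j\le\max\big(d_{\lfloor j/2\rfloor},d_{\lceil j/2\rceil}\big)+\frac{C\log(jK)}{\sqrt j}.
\end{equation}
Each iteration of \eqref{e.halving} reduces the index by a factor of at least $3/2$. Summing the errors gives $\sup_jd_j\le C\log K$.

For large $n$, write $n=jK+r$ with $K\le r<2K$. Then $\mathsf W(\lambda_n,\lambda_{jK})\le C\log n+(\Var Y_r)^{1/2}=o(\sqrt n)$. Put $\sigma_K^2:=\Var Y_K/K$. The classical central limit theorem holds in the metric $\mathsf W$, so
\[
\limsup_{n\to\infty}\ \mathsf W\Big(\text{law of }\frac{Y_n-\E Y_n}{\sqrt n},\ \mathcal N(0,\sigma_K^2)\Big)\le\frac{C\log K}{\sqrt K}.
\]
By the triangle inequality, $(\sigma_K)$ is a Cauchy sequence. Call its limit $\sigma$. Sending $K\to\infty$ proves the central limit theorem with the centering $\E Y_n$.

For the means, the numbers $|j^{-1}\E Y_{jK}-\E Y_K|$ also satisfy \eqref{e.halving}, so they are at most $C\log K$. It follows that $\limsup_n|\E Y_n/n-\E Y_K/K|\le C(\log K)/K$. Hence $\E Y_n/n$ has a limit $h$, and $|\E Y_K-hK|\le C\log K$.
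\end{proof}

\section{Spatial decorrelation}\label{a.cov}

\begin{proof}[Proof of Lemma~\ref{l.cov}]
The covariance is at most $\E(X_t\wedge L)^2\le L$ in absolute value, so we may assume $|z|\geq10$.

By \cite[Proposition 1.5]{Tsai}, the SHF is the limit in law of the fundamental solution of the stochastic heat equation, at the critical coupling, with the noise mollified in space by a compactly supported kernel of width $\e$. Let $X^\e_{t,z}$ be the analog of $X_{t,z}$ for this equation. The mean measure is the same for all $\e$, so vague convergence implies that $(X^\e_{t,0},X^\e_{t,z})$ converges in law to $(X_{t,0},X_{t,z})$. It suffices to prove the bound for small $\e$.

In the Feynman--Kac formulas for $X^\e_{t,0}$ and $X^\e_{t,z}$, keep only the paths that stay within distance $|z|/4$ of their starting points. For small $\e$, the two restricted variables depend on the white noise in disjoint regions, so they are independent. The restriction changes each variable in $L^1$ by the probability that a Brownian motion moves farther than $|z|/4$ by time $t$. This probability is at most $Ce^{-|z|^2/Ct}$. The covariance of the variables truncated at $L$ changes by at most $4L$ times this amount.
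\end{proof}

\begin{thebibliography}{BCCNP}

\bibitem[BBM]{BBM} G. Ben Arous, L. Bogachev, and S. Molchanov. Limit theorems for sums of random exponentials. \emph{Probab. Theory Related Fields} 132, 2005.

\bibitem[BCT]{BCT} Q. Berger, F. Caravenna, and N. Turchi. Strong disorder for Stochastic Heat Flow and 2D directed polymers. arXiv:2508.02478.

\bibitem[BN]{BN} Q. Berger and S. Nakajima. Sharp behavior of the free energy for the two-dimensional directed polymer model. arXiv:2605.30707.

\bibitem[BTZ]{BTZ} Q. Berger, N. Turchi, and N. Zygouras. Fractional moments of the Stochastic Heat Flow and 2D directed polymers. arXiv:2608.13359.

\bibitem[BCCNP]{BCCNP} C. Bernardin, R. Chetrite, R. Chhaibi, J. Najnudel, and C. Pellegrini. Spiking and collapsing in large noise limits of SDEs. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem[Bir]{Bir} M. Birkner. A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} 9, 2004.

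\bibitem[CSZ23]{CSZ23} F. Caravenna, R. Sun, and N. Zygouras. The critical 2d Stochastic Heat Flow. \emph{Invent. Math.} 233, 2023.

\bibitem[CSZ25]{CSZ25} F. Caravenna, R. Sun, and N. Zygouras. Singularity and regularity of the critical 2D Stochastic Heat Flow. arXiv:2504.06128.

\bibitem[CD]{CD} S. Chatterjee and P. Dey. Central limit theorem for first-passage percolation time across thin cylinders. \emph{Probab. Theory Related Fields} 156, 2013.

\bibitem[CM]{CM} J. Clark and B. Mian. Continuum polymer measures corresponding to the critical 2d stochastic heat flow. arXiv:2409.01510.

\bibitem[CT]{CT} J. Clark and L.-C. Tsai. Conditional GMC within the stochastic heat flow. arXiv:2507.16056.

\bibitem[CrM]{CrM} M. Cranston and S. Molchanov. Quenched to annealed transition in the parabolic Anderson problem. \emph{Probab. Theory Related Fields} 138, 2007.

\bibitem[GQT]{GQT} Y. Gu, J. Quastel, and L.-C. Tsai. Moments of the 2D SHE at criticality. \emph{Probab. Math. Phys.} 2, 2021.

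\bibitem[Ham]{Ham} J. M. Hammersley. Generalization of the fundamental theorem on subadditive functions. \emph{Proc. Cambridge Philos. Soc.} 58, 1962.

\bibitem[Lac]{Lac} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294, 2010.

\bibitem[Leh]{Leh} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 2013.

\bibitem[LX]{LX} Z. Liu and Z. Xie. Moments comparison inequalities for critical 2d Stochastic Heat Flow, polymers and GMC. arXiv:2609.12820.

\bibitem[Tsai]{Tsai} L.-C. Tsai. Stochastic heat flow by moments. arXiv:2410.14657.

\end{thebibliography}

\end{document}
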